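\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks,citecolor=blue,urlcolor=blue]{hyperref}

\def\eps{\varepsilon}
\def\Q{\mathbb{Q}}
\def\P{\mathbb{P}}
\def\E{\mathbb{E}}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Fp}{\mathbb F_p}
\newcommand{\A}{\mathcal A}
\newcommand{\F}{\mathcal F}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\reg}{\operatorname{reg}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{section}

\title{Games Without Equilibria on Unimodular Random Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

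\begin{document}
\maketitle

\begin{abstract}
We determine when the infinite-player model for games on sparse networks is guaranteed to have an equilibrium. Players occupy the vertices of a unimodular random graph, have strongly concave utilities, and respond to the average action of their neighbors with Lipschitz constant $\rho$. If $\rho\le1$, there is an equilibrium described by a representative player. For every $\rho>1$, we construct a game with bounded degrees, finitely many types and a compact convex action set that has no unimodular equilibrium, whatever randomization is allowed. In every unimodular action profile, a fixed fraction of the players can gain a fixed amount by deviating. Mixed equilibria of games with finitely many actions can fail to exist as well, so Nash's theorem does not extend to unimodular random graphs. The proof is self-contained, and it also yields an explicit counterexample to the Aldous--Lyons conjecture.
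\end{abstract}

\begin{description}
\item[Mathematics Subject Classification (2020):] 91A07, 91A43, 37A20, 47H10, 60C05
\item[Keywords:] network games, sparse graphs, unimodularity, Nash equilibrium, representative player, fixed points, property (T)
\end{description}

\section{Introduction}
In a network game, the payoff of a player depends on her own action and on the actions of her neighbors in a graph. When the graph is large, one would like to replace it by a limit object and to describe equilibrium through a single representative player. For dense graphs this is achieved by graphon games \cite{PO}, for which equilibria exist under continuity and convexity assumptions, with no restriction on the strength of the interaction \cite{LS2}.

For sparse graphs, the relevant notion of limit is local weak convergence \cite{AS,BS}, and the role of graphons is taken by unimodular random graphs \cite{AL}. Lacker and Soret \cite{LS1} raised the problem of finding an intrinsic infinite-player model in this regime. Neuman and Tuschmann \cite{NT1} proposed such a model. They proved existence, uniqueness, locality and convergence of equilibria when the best response is a contraction, that is, when its Lipschitz constant $\rho$ is less than one. In \cite{NT2} they asked whether network games have an analogue of the representative player, and they answered this for potential games under convexity assumptions. Control problems on graphings are treated in \cite{JNT}.

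On a finite graph, no contraction or potential is needed for existence, because Brouwer's theorem applies \cite{Nash}. The most basic question about the infinite-player model is whether the same is true there:
\begin{center}
\emph{Does every concave game on a unimodular random graph have an equilibrium?}
\end{center}
With compact action sets, each realization of the graph carries an equilibrium by Tychonoff's fixed point theorem. For the root to be a representative player, however, the graph must remain unimodular after the actions are attached to it. We call such an object a unimodular equilibrium. This notion is very permissive. It contains the action rules of \cite{NT2}, measurable equilibria on graphings, all local weak limits of finite-player equilibria, and any selection that uses additional invariant randomness.

The closest earlier results concern games that have no measurable equilibrium on a prescribed probability space. Such examples are due to Simon \cite{Simon}, Hellman \cite{Hellman}, and Simon and Tomkowicz \cite{ST}; see also \cite{BST} for coloring rules formulated through finitely additive measures. To our knowledge, these constructions use amenable or tree-like orbit graphs. Unimodular graphs of both kinds are limits of finite graphs \cite{AL,EL}, and on such limits a unimodular equilibrium always exists (Proposition~\ref{prop:sofic}). Any counterexample must therefore be a unimodular graph that is not a limit of finite ones. The Aldous--Lyons conjecture asserted that there are no such graphs. It was disproved in \cite{BCLV,BCV} by an undecidability argument, which does not address the existence of equilibria.

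\paragraph{Our main contributions.} We answer the question in the negative and find the exact interaction strength at which existence breaks down.
\begin{enumerate}
\item[\textbf{(i)}] \textbf{Nonexistence.} For every $\rho>1$, Theorem~\ref{thm:main} gives a game that meets the hypotheses of \cite{NT1} on utilities and action sets, apart from the contraction condition, and has no unimodular equilibrium. It does not even have a unimodular profile in which almost all players are almost optimal.
\item[\textbf{(ii)}] \textbf{Sharpness.} For $\rho\le1$, Theorem~\ref{thm:exist} produces an equilibrium given by an action rule. Hence $\rho=1$ is the threshold.
\item[\textbf{(iii)}] \textbf{Mixed strategies.} Corollary~\ref{cor:finite} gives a game with finitely many actions and no unimodular mixed equilibrium.
\item[\textbf{(iv)}] \textbf{Finite approximation.} By Corollary~\ref{cor:AL}, our graph is a counterexample to the Aldous--Lyons conjecture. The argument is independent of \cite{BCLV,BCV}, and the property of finite graphs that fails in it is Brouwer's theorem.
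\end{enumerate}

The construction has three steps. First, we build a graph on which certain labelings form an error-correcting code that the players can decode by local computations. This remains true after any invariant randomness is added. Second, the code carries a locally computable bijection onto the code with one word removed. The codewords therefore lie on paths of which exactly one has a beginning and none has an end. Third, we define a local rule whose fixed points could only lie at the end of a path.

Several ingredients are borrowed. The spectral estimate is the angle criterion for property (T) of \cite{DJ,EJ}, and our group resembles the groups of polynomial automorphisms in \cite{CK}. The code uses the linearity test of \cite{BLR} and a product test in the spirit of \cite{ALMSS}. The last step adapts the path construction of Hirsch, Papadimitriou and Vavasis \cite{HPV}, which Rubinstein \cite{Rub} combined with codes; compare also \cite{LinS}. Property (T) was used as an obstruction to finite approximation by Kun and Thom \cite{KT}. As far as we know, it is also central to the non-sofic group announced by OpenAI in 2026. What is new here is a code whose path structure persists in every unimodular extension, and the resulting failure of equilibrium existence. We prove all the statements about groups and codes that are specific to our construction.

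\paragraph{Structure of the paper.} Section~\ref{sec:prelim} recalls unimodular random graphs, and Section~\ref{sec:model} defines the game. The results are stated in Section~\ref{sec:results} and proved in Sections~\ref{sec:proof-exist}--\ref{sec:proof-main}. The main construction is in Section~\ref{sec:rule}.

\section{Preliminaries}\label{sec:prelim}
\subsection{Marked Graphs}
Graphs are simple, countable and locally finite. For a Polish space $\mathcal X$, let $\mathcal G_*[\mathcal X]$ be the space of isomorphism classes of connected rooted graphs with vertex marks in $\mathcal X$. It carries the local topology: two elements are close if large balls around their roots are isomorphic, with corresponding marks close. A sequence of finite marked graphs converges in the local weak sense if the component of a uniformly chosen root converges in distribution. A random element of $\mathcal G_*[\mathcal X]$ is called \emph{sofic} if it is such a limit.

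\subsection{Unimodularity}
\begin{definition}
A random rooted marked graph $(G,o)$ with law $\Q$ is unimodular if
\begin{equation}\label{eq:MTP}
\E_\Q\sum_{v\in G}F(G,o,v)=\E_\Q\sum_{v\in G}F(G,v,o)
\end{equation}
for every nonnegative Borel function $F$ of isomorphism classes of doubly rooted marked graphs.
\end{definition}
We use the following standard facts from \cite{AL}. Sofic graphs are unimodular, and unimodularity is preserved by weak limits. A property that holds almost surely at the root of a unimodular graph holds almost surely at every vertex. Finally, given finitely many measure-preserving Borel bijections of a standard probability space, the graph that they generate on the orbit of a random point is unimodular, for any choice of Borel marks. Such a measurable graph is called a graphing.

\section{Model Setup}\label{sec:model}
\subsection{Formulation of the Game}
We follow \cite{NT1}. Let $\A$ be a separable real Hilbert space. In \cite{NT1} it is a space of square-integrable adapted processes, and a deterministic game with $N$ dates corresponds to $\A=\R^N$. Each vertex $v$ of a graph $G$ is a player, who has a type $\theta_v\in\A$ and chooses an action $a_v\in\A_0\subset\A$. Her utility is $U(a_v,z_v(a),\theta_v)$, where
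\[
z_v(a):=\frac1{\deg(v)}\sum_{u\sim v}a_u,
\]
and $z_v(a):=0$ if $v$ is isolated.

\begin{assumption}\label{ass}
The set $\A_0$ is nonempty, closed, bounded and convex. For all $z,\theta\in\A$, the function $U(\cdot,z,\theta)$ is continuously G\^ateaux differentiable and strongly concave with constant $\gamma_U>0$. Its gradient is Lipschitz in $z$ and in $\theta$, with constants $\ell_U$ and $\ell_\theta$.
\end{assumption}

Set $\rho_U:=\ell_U/\gamma_U$. The contraction condition of \cite{NT1} is $\rho_U<1$, and we do not impose it. Under Assumption~\ref{ass}, the maximizer $\beta(z,\theta)$ of $U(\cdot,z,\theta)$ over $\A_0$ exists and is unique. Adding the variational inequalities for two maximizers gives
\begin{equation}\label{eq:beta}
\|\beta(z,\theta)-\beta(z',\theta')\|\le\rho_U\|z-z'\|+\frac{\ell_\theta}{\gamma_U}\|\theta-\theta'\|.
\end{equation}

\subsection{Unimodular Equilibria}
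\begin{definition}
Let $(G,o,\theta)$ be a unimodular random marked graph. A unimodular action profile is a unimodular random element $(G,o,\theta,a)$ of $\mathcal G_*[\A\times\A_0]$ in which $(G,o,\theta)$ has the given law. Its regret is
\[
\reg:=\max_{b\in\A_0}U(b,z_o(a),\theta_o)-U(a_o,z_o(a),\theta_o).
\]
It is a unimodular equilibrium if $\reg=0$ almost surely.
\end{definition}

A Borel map $\mathsf a:\mathcal G_*[\A]\to\A_0$ is called an action rule. It defines a unimodular action profile by $a_v:=\mathsf a(G,v,\theta)$. This is the representative-player formulation of \cite{NT2}. A general unimodular action profile may use further randomness, with arbitrary dependence between the players.

\section{Main Results}\label{sec:results}
\subsection{Existence}\label{subsec:exist}
We begin with two short consequences of classical fixed point theorems. They show where a counterexample cannot be found.

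\begin{theorem}\label{thm:exist}
Suppose that Assumption~\ref{ass} holds with $\rho_U\le1$. Then every unimodular random marked graph with finite expected degree has a unimodular equilibrium given by an action rule.
\end{theorem}

\begin{proposition}\label{prop:sofic}
Suppose that Assumption~\ref{ass} holds and that $\A_0$ is compact. Then every sofic marked graph has a unimodular equilibrium.
\end{proposition}

Both statements are proved in Section~\ref{sec:proof-exist}.

\subsection{Nonexistence}\label{subsec:nonexist}
Our main result shows that the bound in Theorem~\ref{thm:exist} cannot be improved, even if one allows randomization and approximation.

\begin{theorem}\label{thm:main}
For every $\rho>1$ there exist
\begin{itemize}
\item a Euclidean space $\A$ and a closed ball $\A_0\subset\A$,
\item a utility $U$ satisfying Assumption~\ref{ass} with $\rho_U\le\rho$,
\item a unimodular random marked graph $(G,o,\theta)$ with bounded degrees and finitely many types,
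\end{itemize}
and $\eps>0$, such that the law $\Q$ of every unimodular action profile satisfies
\[
\Q(\reg>\eps)>\eps.
\]
In particular, the game has no unimodular equilibrium.
\end{theorem}

\begin{remark}
Consider any graphing with types whose rooted marked graph has the law of $(G,o,\theta)$. Every measurable choice of actions on it defines a unimodular action profile. So none of these graphings has a measurable equilibrium, and none has a measurable profile in which all but an $\eps$-fraction of the players are $\eps$-optimal.
\end{remark}

The same phenomenon occurs in Nash's original setting. If the action set is a finite set $\mathcal N$, a mixed profile assigns to each player a probability measure on $\mathcal N$, and the players randomize independently. A unimodular mixed equilibrium is a unimodular marking by such measures in which, almost surely, each player maximizes her expected utility.

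\begin{corollary}\label{cor:finite}
In Theorem~\ref{thm:main}, there is a finite set $\mathcal N\subset\A_0$ such that the game with action set $\mathcal N$ has no unimodular mixed equilibrium.
\end{corollary}

\begin{corollary}\label{cor:AL}
The marked graph of Theorem~\ref{thm:main} is unimodular but not sofic.
\end{corollary}

The construction is carried out in Section~\ref{sec:rule}, and the three results are deduced from it in Section~\ref{sec:proof-main}.

\begin{remark}
By Proposition~\ref{prop:sofic}, the failure cannot occur on a limit of finite networks. Theorem~\ref{thm:main} shows that any general existence theorem beyond $\rho_U\le1$ has to use more about the graph than the mass-transport principle \eqref{eq:MTP}. The degrees and the dimension of $\A$ in our example are very large. We do not treat the case of one-dimensional actions.
\end{remark}

\section{Proofs of the Results in Section~\ref{subsec:exist}}\label{sec:proof-exist}
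\begin{proof}[Proof of Theorem~\ref{thm:exist}]
Consider the Hilbert space of Borel maps $\mathsf a:\mathcal G_*[\A]\to\A$ with squared norm $\E[(\deg(o)\vee1)\|\mathsf a(G,o,\theta)\|^2]$. The action rules form a nonempty, closed, bounded, convex subset. For a rule $\mathsf a$ with profile $a$, let $T\mathsf a$ be the rule $(G,o,\theta)\mapsto\beta(z_o(a),\theta_o)$. By \eqref{eq:beta}, Jensen's inequality and \eqref{eq:MTP},
\[
\|T\mathsf a-T\mathsf a'\|^2\le\E\sum_{v\sim o}\|a_v-a'_v\|^2=\E\big[\deg(o)\|a_o-a'_o\|^2\big]\le\|\mathsf a-\mathsf a'\|^2.
\]
A nonexpansive self-map of a nonempty, closed, bounded, convex subset of a Hilbert space has a fixed point \cite{Browder}. A fixed point of $T$ is an equilibrium.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:sofic}]
Let finite marked graphs $(G_n,\theta^n)$ converge to $(G,o,\theta)$. By \eqref{eq:beta} and Schauder's theorem, each has an equilibrium $a^n$. Since $\A_0$ is compact, the uniformly rooted graphs $(G_n,\theta^n,a^n)$ are tight. Every limit point is a unimodular action profile. It satisfies $a_o=\beta(z_o(a),\theta_o)$ almost surely, because this condition is closed in the local topology.
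\end{proof}

\section{A Local Rule Without Fixed Points}\label{sec:rule}
We construct a group $\Gamma$, a class of measure-preserving actions of $\Gamma$, and a continuous rule of finite range that has no fixed point on any of them (Proposition~\ref{prop:rule}). Products in $\Gamma$ are compositions of maps, so that $(f\circ g)\circ g'=f\circ(gg')$.

\subsection{The Group}
Fix a prime $p>10^{12}$, and let $K:=\Fp^{\Z}$ with coordinatewise addition and multiplication. Let $\sigma$ be the shift, $(\sigma x)(j)=x(j+1)$. Let $\kappa$ be the operator on $K$ that changes the sign of all coordinates $j<0$. Then
\[
\iota:=\kappa\sigma^{-1}\kappa\sigma
\]
changes the sign of coordinate $0$ only. Let $R$ be the $\Fp$-algebra of operators generated by $\sigma$, $\sigma^{-1}$ and $\kappa$.

Let $X:=K^{10}$ with its Haar probability measure. We call its coordinates the data registers $x_1,\dots,x_6$ and the work registers $w_1,\dots,w_4$. If $y$ is a register and $t$ is a continuous $K$-valued function of the other registers, the \emph{gate} $[y;t]$ is the bijection of $X$ that adds $t$ to $y$. It preserves the measure. We call $y$ its target, and the registers occurring in $t$ its sources. If $t$ is additive in $y$ and $s$ does not depend on $y'$, then
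\begin{equation}\label{eq:comm}
[y;s]^{-1}\,[y';t]\,[y;s]\,[y';t]^{-1}=[y';t|_{y=s}].
\end{equation}

The \emph{basic gates} are the following, where $a\in\Fp$, $r\in\{1,\sigma,\sigma^{-1},\kappa\}$ and $1\le i\le6$:
\begin{equation}\label{eq:basic}
\begin{gathered}
{}[w_2;a\,rw_1],\qquad[w_3;aw_2],\qquad[w_4;aw_3],\qquad[w_1;aw_4],\\
[w_3;aw_1w_2],\qquad[w_1;ax_i],\qquad[x_i;aw_4].
\end{gathered}
\end{equation}
As $a$ varies, they form $20$ groups of order $p$. Let $\Gamma$ be the group that they generate.

The group $\SL_6:=\SL_6(\Fp)$ acts on the data registers. A \emph{form} is an $\Fp$-linear combination of $x_1,\dots,x_6$. For a subspace $V$ of forms, let $\Gamma_V$ be generated by the basic gates whose target is a work register, together with the maps $\prod_i[x_i;b_iw_4]$ for all $b\in\Fp^6$ annihilated by $V$. Then $\Gamma_{\{0\}}=\Gamma$, the group $\Gamma_V$ decreases as $V$ grows, and
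\begin{equation}\label{eq:conj}
g^{-1}\Gamma_Vg=\Gamma_{V\circ g},\qquad g\in\SL_6.
\end{equation}
In subscripts we write $i$ for $x_i$. For example, $\Gamma_{12}$ belongs to the span of $x_1$ and $x_2$, and $1+2$ denotes the form $x_1+x_2$.

\begin{lemma}\label{lem:gates}
Let $V$ be spanned by a set $I$ of data registers. Then $\Gamma_V$ contains $[y;ry']$ for all $r\in R$ and all distinct registers $y,y'$ with $y\notin I$. It also contains $[x_k;x_1x_2]$ whenever $k\ge3$ and $x_k\notin I$.
\end{lemma}
\begin{proof}
The linear gates in \eqref{eq:basic} give a simple directed path from $y'$ to $y$ whose inner vertices are work registers. Applying \eqref{eq:comm} along it yields $[y;ay']$ for $a\in\Fp$. In particular, $\Gamma_V$ contains $\SL_4(\Fp)$ acting on the work registers. Conjugating by this group gives $[w_i;rw_j]$ for all $i\ne j$ and each generator $r$ of $R$. Products and \eqref{eq:comm} extend this to all $r\in R$. At most two further commutators move the source and the target to data registers.

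For the last claim, start from $[w_3;w_1w_2]$ and apply \eqref{eq:comm} successively with $[w_1;x_1]$, $[w_2;x_2]$ and $[x_k;w_3]$.
\end{proof}

Thus $\SL_6\subset\Gamma$. The stabilizer of the form $x_1$ in $\SL_6$ is generated by the gates $[x_j;ax_i]$ with $j\ne1$, so it lies in $\Gamma_1$.

For an invertible $r\in R$, let $d_i(r)$ be the map that applies $r$ to $x_i$ and $r^{-1}$ to $w_4$. By Whitehead's identity, the matrix $\mathrm{diag}(r,r^{-1})$ is a product of elementary matrices over $R$. Hence $d_i(r)\in\Gamma_j$ for all $j\neq i$. Define
\[
\hat r:=d_6(r)\cdots d_1(r),\qquad d:=d_1(\iota),\qquad\mu:=[x_5;x_1x_2],\qquad\tau:=[x_5;x_1].
\]
The map $\hat r$ applies $r$ to every data register and $r^{-6}$ to $w_4$, so it commutes with $\SL_6$. Conjugation by $\hat r^{\pm1}$ fixes $[w_3;aw_1w_2]$ and turns each linear gate into a linear gate with the same target. By Lemma~\ref{lem:gates}, $\hat r$ normalizes $\Gamma_1$. Since $\sigma$ is a ring automorphism and $\kappa^2=\iota^2=1$, we also have
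\begin{equation}\label{eq:shift}
\hat\sigma\mu=\mu\hat\sigma,\qquad\hat\sigma^{-1}\hat\kappa\hat\sigma=\hat\iota\hat\kappa.
\end{equation}
Finally, for $c\in\Fp$,
\begin{equation}\label{eq:piece}
\mu d=\tau^cd\tau^{-c}\mu\quad\text{on the set }\{x_2(0)=c\}.
\end{equation}
Indeed, the left side adds $x_1x_2+(\iota x_1-x_1)x_2$ to $x_5$, and the right side adds $x_1x_2+c(\iota x_1-x_1)$. These agree because $\iota x_1-x_1$ is supported at coordinate $0$. On the other registers both sides act as $d$.

\subsection{Almost Independence}
Let $\Gamma$ act by measure-preserving maps on a standard probability space $(\Omega,\P)$. Let $\F_V$ be the $\sigma$-algebra of $\Gamma_V$-invariant sets, and let $\E_V$ be the corresponding conditional expectation. The next lemma holds for every such action. This is why additional randomness will not help the players. Put $\eta:=1/100$.

\begin{lemma}\label{lem:indep}
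For all subspaces $V,V'$ of forms, in the operator norm of $L^2(\Omega)$,
\[
\|\E_V\E_{V'}-\E_{V\cap V'}\|\le\eta.
\]
Moreover, $\E_V$ is a norm limit of convex combinations of the operators $f\mapsto f\circ g$, $g\in\Gamma$. The combinations and the rate do not depend on the action.
\end{lemma}
\begin{proof}
Let $P_1,\dots,P_{20}$ be the averaging projections of the groups in \eqref{eq:basic}, let $Q_i:=1-P_i$, and put $c:=p^{-1/2}$. For no two of these groups is the target of each a source of the other. If neither target is a source of the other group, the two groups commute. Otherwise, by \eqref{eq:comm}, their commutators are gates that commute with both, and they generate a quotient of the Heisenberg group of order $p^3$. An irreducible representation of that group has dimension $1$ or $p$. In the second case, the two subgroups fix one line each, and unit vectors on these lines have an inner product of modulus $c$. In all cases $\|P_iP_j-P_jP_i\|\le c$, and the nonzero spectrum of $Q_i+Q_j$ lies in $[1-c,2]$. The latter gives
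\[
Q_iQ_j+Q_jQ_i\ge-c\,(Q_i+Q_j).
\]

For a set $J$ of indices, let $\Delta_J:=\sum_{i\in J}Q_i$, and let $P_J$ be the projection onto its kernel. Summing over pairs gives $\Delta_J^2\ge(1-19c)\Delta_J$. So the spectrum of $\Delta_J$ lies in $\{0\}\cup[1/2,20]$, and $(1-\Delta_J/20)^n\to P_J$ at a universal rate.

Let $\Pi$ be a product of at most $40$ projections $P_i$, $i\in J$, in which every $i\in J$ occurs. Commuting $Q_i$ to the right until it meets $P_i$ gives $\|Q_i\Pi\|\le40c$. Since $P_J\Pi=P_J$,
\[
\|\Pi-P_J\|\le2\|\Delta_J\Pi\|\le1600c.
\]
Apply this to $\prod_{i\in J}P_i$, to $\prod_{i\in J'}P_i$ and to their product. We obtain $\|P_JP_{J'}-P_{J\cup J'}\|\le4800c\le\eta$.

By \eqref{eq:conj}, we may assume that $V$ and $V'$ are both spanned by data registers. Then $\E_V=P_J$, $\E_{V'}=P_{J'}$ and $\E_{V\cap V'}=P_{J\cup J'}$ for suitable $J,J'$, and both claims follow.
\end{proof}

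From now on the action is ergodic, so that $\E_{\{0\}}=\E$. If $V\cap V'=\{0\}$ and $h$ is $\F_{V'}$-measurable with values in $[0,1]$, then
\begin{equation}\label{eq:mix1}
\|\E_Vh-\E h\|_2\le\eta\sqrt{\E h}.
\end{equation}
In particular, for $B\in\F_V$ and $B'\in\F_{V'}$,
\begin{equation}\label{eq:mix2}
|\P(B\cap B')-\P(B)\P(B')|\le\eta\sqrt{\P(B)\P(B')}.
\end{equation}

\subsection{Codewords}
Let $f$ be $\F_1$-measurable and let $v$ be a nonzero form. Set $f_v:=f\circ g$, where $g\in\SL_6$ satisfies $x_1\circ g=v$. This does not depend on the choice of $g$, and $f_1=f$. We have $f_v\circ g=f_{v\circ g}$ for all $g\in\SL_6$, and $f_v$ is $\F_V$-measurable whenever $v\in V$.

We identify functions that agree almost surely. An $\F_1$-measurable function $\ell:\Omega\to\Fp$ is called \emph{linear} if
\[
\ell_{1+2}=\ell_1+\ell_2.
\]
Then $\ell_{v+v'}=\ell_v+\ell_{v'}$ for all linearly independent $v,v'$, because $\SL_6$ is transitive on such pairs. The linear functions form a vector space, which is preserved by $\ell\mapsto\ell\circ\hat r$. A linear function is called \emph{multiplicative} if
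\[
\ell_5\circ\mu=\ell_5+\ell_1\ell_2.
\]
The \emph{code} is the set
\[
D:=\{\ell:\ \ell\text{ is multiplicative and }\ell\circ\hat\kappa=\ell\}.
\]
On $X$, the coordinate functions $x_1(j)$ with $j\ge0$ satisfy these identities.

\begin{definition}\label{def:admissible}
An admissible system is an ergodic measure-preserving action of $\Gamma$ on $(\Omega,\P)$, together with a nonzero codeword $e\in D$, such that $e\circ\hat\iota=-e$ and
\begin{equation}\label{eq:piece2}
\mu d=\tau^cd\tau^{-c}\mu\quad\text{almost surely on }\{e_2=c\},\text{ for every }c\in\Fp.
\end{equation}
\end{definition}
The model for $e$ is $x_1(0)$; see \eqref{eq:piece}. Fix an admissible system. We first show that the defining identities cannot fail by a small amount for a linear function.

\begin{lemma}\label{lem:gap}
Let $\ell$ be linear.
\begin{itemize}
\item[\textbf{(i)}] If $\ell\ne0$, then $\P(\ell\ne0)\ge2/5$.
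\item[\textbf{(ii)}] If $\ell$ is not multiplicative, then $\P(\ell_5\circ\mu\ne\ell_5+\ell_1\ell_2)\ge1/5$.
\end{itemize}
\end{lemma}
\begin{proof}
(i) Let $\epsilon:=\P(\ell\neq0)$. If $\ell_1\ne0$, then $\ell_{1+2}\ne0$ or $\ell_2\ne0$. By \eqref{eq:mix2}, $\epsilon\le2(\epsilon^2+\eta\epsilon)$. So $\epsilon=0$ or $\epsilon\ge1/2-\eta$.

(ii) We claim that $q:=\ell_5\circ\mu-\ell_5$ is $\F_{12}$-measurable. Let $\mu':=[x_6;x_1x_2]$ and $g:=[x_6;-x_5]$. Then $g\mu\mu'=\mu g$ and $\mu\in\Gamma_6$, so $\mu\mu'$ fixes $\ell_6\circ g=\ell_6-\ell_5$. Since $\mu$ and $\mu'$ commute and $\mu'\in\Gamma_5$, this says that
\[
q=\ell_6\circ\mu'-\ell_6.
\]
Consider a basic gate whose target is neither $x_1$ nor $x_2$. If it does not involve $x_5$, it commutes with $\mu$ and fixes $\ell_5$, so it fixes $q$. If it involves $x_5$, it does not involve $x_6$, and it fixes $q$ by the second expression. These gates generate $\Gamma_{12}$, which proves the claim.

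For linearly independent forms $v,v'$ in $x_1,\dots,x_4$, let
\[
\mu_{v,v'}:=[x_5;vv'],\qquad q_{v,v'}:=\ell_5\circ\mu_{v,v'}-\ell_5,\qquad b_{v,v'}:=q_{v,v'}-\ell_v\ell_{v'}.
\]
Let $g\in\SL_4(\Fp)$ act on $x_1,\dots,x_4$ with $x_1\circ g=v$ and $x_2\circ g=v'$. Then $\mu_{v,v'}=g^{-1}\mu g\in\Gamma_{1234}$, $q_{v,v'}=q\circ g$ and $b_{v,v'}=b_{1,2}\circ g$. Hence $q_{v,v'}$ and $b_{v,v'}$ are measurable with respect to $\F_V$, where $V$ is the span of $v,v'$. In particular, all the gates $\mu_{\cdot,\cdot}$ fix all the functions $q_{\cdot,\cdot}$, so the increments of $\ell_5$ add up when these gates are composed. From
\[
x_1x_2=(x_1+x_3)(x_2+x_4)-(x_1+x_3)x_4-x_3(x_2+x_4)+x_3x_4
\]
and the linearity of $\ell$, we get
\[
b_{1,2}=b_{1+3,2+4}-b_{1+3,4}-b_{3,2+4}+b_{3,4}.
\]
Each of the four pairs on the right spans a plane that meets the span of $x_1,x_2$ trivially. With $\epsilon:=\P(b_{1,2}\neq0)$, \eqref{eq:mix2} gives $\epsilon\le4(\epsilon^2+\eta\epsilon)$. So $\epsilon=0$ or $\epsilon\ge1/4-\eta$.
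\end{proof}

Write $Sf:=f\circ\hat\sigma$. The next lemma could not hold for a finite code.

\begin{lemma}\label{lem:line}
The map $S$ is a bijection from $D$ onto $D\setminus\{e\}$.
\end{lemma}
\begin{proof}
Let $\ell\ne e$ be multiplicative. We show that the linear function $u:=\ell\circ\hat\iota-\ell$ vanishes. Since $d_i(\iota)\in\Gamma_1$ for $i\ne1$, we have $\ell_1\circ d=\ell_1+u_1$. Also $d$ fixes $\ell_2$ and $\ell_5$. Therefore
\[
\ell_5\circ(\mu d)=\ell_5+\ell_1\ell_2+u_1\ell_2.
\]
On the other hand, $\tau$ and $\mu$ fix $\ell_1$ and $u_1$. Composing $\ell_5$ successively with $\tau^c$, $d$, $\tau^{-c}$ and $\mu$ gives
\[
\ell_5+c\ell_1,\qquad\ell_5+c\ell_1+cu_1,\qquad\ell_5+cu_1,\qquad\ell_5+\ell_1\ell_2+cu_1.
\]
By \eqref{eq:piece2}, $u_1(\ell_2-e_2)=0$ almost surely. If $u\neq0$, then Lemma~\ref{lem:gap}(i) and \eqref{eq:mix2} show that both factors are nonzero with probability at least $4/25-\eta>0$. Hence $u=0$.

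By \eqref{eq:shift}, $S$ permutes the multiplicative functions, and $S(D)$ consists of those $\ell$ with $\ell\circ(\hat\iota\hat\kappa)=\ell$. For $\ell\ne e$, we have just seen that this is equivalent to $\ell\circ\hat\kappa=\ell$. For $\ell=e$ it fails, because $e\circ(\hat\iota\hat\kappa)=-e\ne e$.
\end{proof}

The following is the argument of \cite{BLR}, with independence replaced by Lemma~\ref{lem:indep}.

\begin{lemma}\label{lem:BLR}
Let $f:\Omega\to\Fp$ be $\F_1$-measurable, and suppose that $\epsilon:=\P(f_{1+2}\ne f_1+f_2)\le1/12$. Then there is a linear $\ell$ with $\P(f\ne\ell)\le4\epsilon$.
\end{lemma}
\begin{proof}
For linearly independent $v,v'$, let $W_{v,v'}:=f_{v+v'}-f_{v'}$ and $B_{v,v'}:=\{W_{v,v'}\ne f_v\}$. Each $B_{v,v'}$ has probability $\epsilon$. We use boldface for the indicator vector in $\R^{\Fp}$ of an $\Fp$-valued function. Put $m:=\E_1\mathbf W_{1,2}$. Then also $m=\E_1\mathbf W_{1,3}$, since the stabilizer of $x_1$ in $\SL_6$ lies in $\Gamma_1$. Let $f'$ be an $\F_1$-measurable maximizer of $c\mapsto m(c)$. Then $\P(W_{1,2}\ne f')\le\P(W_{1,2}\ne f)=\epsilon$, so $\P(f'\ne f)\le2\epsilon$.

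Let $\xi_0$ be the pointwise Euclidean norm of
\[
\E_{12}\mathbf W_{1,3}-m=(\E_{12}\E_{13}-\E_1)(\mathbf W_{1,3}-\mathbf f).
\]
By Lemma~\ref{lem:indep}, $\|\xi_0\|_2\le\eta\sqrt{2\epsilon}$. We have
\[
\P(W_{1,2}=W_{1,3}\mid\F_1)=\E_1\langle\mathbf W_{1,2},\E_{12}\mathbf W_{1,3}\rangle\le|m|^2+\E_1\xi_0\le m(f')+\E_1\xi_0.
\]
Outside $B_{1+2,3}\cup B_{1+3,2}$, both $f_{1+2}+f_3$ and $f_{1+3}+f_2$ equal $f_{1+2+3}$, so that $W_{1,2}=W_{1,3}$. By \eqref{eq:mix1}, the left side above is therefore at least $1-2\epsilon-\xi_1$, where $\|\xi_1\|_2\le2\eta\sqrt\epsilon$. Consequently,
\begin{equation}\label{eq:vote}
\P(W_{1,3}\ne f'_1\mid\F_{12})\le1-m(f')+\xi_0\le2\epsilon+\xi,\qquad\|\xi\|_2\le5\eta\sqrt\epsilon.
\end{equation}

Translate \eqref{eq:vote} by elements of $\SL_6$ that send $(x_1,x_2,x_3)$ to $(x_2,x_1,x_1+x_3)$ and to $(x_1+x_2,x_2,x_3)$. Both preserve $\F_{12}$. This gives the same bound, with translates of $\xi$, for the events $\{W_{2,1+3}\ne f'_2\}$ and $\{W_{1+2,3}\ne f'_{1+2}\}$. Now
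\[
W_{1,3}+W_{2,1+3}=W_{1+2,3}.
\]
So on the $\F_{12}$-measurable event $\{f'_{1+2}\ne f'_1+f'_2\}$, the three conditional probabilities sum to at least $1$, and the three error terms sum to at least $1-6\epsilon\ge1/2$. By Chebyshev's inequality, this event has probability at most $4(15\eta)^2\epsilon\le\epsilon/2$.

Iterating $f\mapsto f'$ gives a sequence that converges in probability to a linear function, at a total distance of at most $4\epsilon$ from $f$.
\end{proof}

\subsection{Local Decoding}
Let $C,C'$ be compact convex subsets of Euclidean spaces. We consider maps $F$ that assign to each admissible system and each measurable $y:\Omega\to C$ a measurable $F(y):\Omega\to C'$.

\begin{definition}
Such a map has finite range if
\[
F(y)=\Phi\big((e\circ g,\,y\circ g)_{g\in\mathsf S}\big)
\]
for a finite set $\mathsf S\subset\Gamma$ and a continuous function $\Phi$, neither depending on the system. It is local if it is a limit in $L^1(\Omega)$ of maps of finite range, uniformly over all admissible systems and all $y$.
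\end{definition}

Maps of finite range are uniformly continuous in $L^1$, with a modulus that does not depend on the system. Hence local maps have the same property, and they are closed under composition, forming tuples, and uniform limits. By Lemma~\ref{lem:indep}, $\E_1$ and $\E$ are local. In particular, a local map may use norms and other expectations, viewed as constant functions.

Let $\Sigma$ be the simplex of probability vectors on $\Fp$, and identify $\Fp$ with its vertices. For $y,y':\Omega\to\Sigma$, let $\|y-y'\|$ be the expected total variation distance. If $\ell$ is $\Fp$-valued, then $\|y-\ell\|=\E[1-y(\ell)]$. By Lemma~\ref{lem:gap}(i), distinct codewords are at distance at least $2/5$. For $y,y'\in\Sigma$, let $y\oplus y'$, $y\ominus y'$ and $y\otimes y'$ be the laws of the sum, difference and product of independent samples. Put $\delta:=1/100$.

\begin{lemma}\label{lem:decode}
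The map $y\mapsto\dist(y,D)\wedge2\delta$ is local. Moreover, there is a $\Sigma$-valued local map $\mathsf D$ such that $\mathsf D(y)=u$ whenever $u\in D$ and $\|y-u\|\le\delta$.
\end{lemma}
\begin{proof}
Write $\bar y:=\E_1y$. Fix a continuous $\mathsf r:\Sigma\to\Sigma$ such that $\mathsf r(m)=c$ whenever $m(c)\ge3/4$. Define the local map
\[
\mathsf C(y):=\mathsf r\big(\E_1[\bar y_{1+2}\ominus\bar y_2]\big).
\]
Let $\ell$ be linear with $\epsilon:=\|y-\ell\|\le1/16$, and put $h:=1-\bar y(\ell)$, so that $\E h=\epsilon$. The vector $\bar y_{1+2}\ominus\bar y_2$ gives mass at least $1-h_{1+2}-h_2$ to $\ell$. By \eqref{eq:mix1}, $\E_1[h_{1+2}+h_2]=2\epsilon+\xi$ with $\|\xi\|_2\le2\eta\sqrt\epsilon$. Thus $\mathsf C(y)=\ell$ unless $\xi>1/8$, and
\begin{equation}\label{eq:correct}
\|\mathsf C(y)-\ell\|\le256\eta^2\epsilon\le\tfrac12\|y-\ell\|.
\end{equation}

Next consider the local map
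\begin{align*}
\mathsf T(y):={}&\|y-\bar y\|+\E\big[1-\max_c\bar y(c)\big]+\|\bar y_{1+2}-\bar y_1\oplus\bar y_2\|\\
&+\|\bar y_5\circ\mu-\bar y_5\oplus(\bar y_1\otimes\bar y_2)\|+\|\bar y\circ\hat\kappa-\bar y\|,
\end{align*}
which vanishes on $D$. Suppose that $\mathsf T(y)$ is small. An $\F_1$-measurable maximizer $f$ of $\bar y(\cdot)$ is within $\mathsf T(y)$ of $y$, and it violates linearity with probability $O(\mathsf T(y))$. By Lemma~\ref{lem:BLR}, there is a linear $\ell$ within $O(\mathsf T(y))$ of $y$. It violates multiplicativity and the identity $\ell\circ\hat\kappa=\ell$ with probability $O(\mathsf T(y))$. By Lemma~\ref{lem:gap}, applied to $\ell$ and to $\ell\circ\hat\kappa-\ell$, both identities hold exactly. So $\ell\in D$. All constants are absolute and $\dist(y,D)\le1$. Hence there is an absolute constant $c_0$ with $\dist(y,D)\le c_0\mathsf T(y)$ for all $y$.

The local maps $\mathsf d_n(y):=\|y-\mathsf C^n(y)\|+c_0\mathsf T(\mathsf C^n(y))$ therefore satisfy $\mathsf d_n(y)\ge\dist(y,D)$. On the set where $\dist(y,D)\le2\delta$, \eqref{eq:correct} shows that $\mathsf C^n(y)$ converges uniformly to the nearest codeword, so $\mathsf d_n(y)\to\dist(y,D)$ uniformly there. Thus $\mathsf d_n\wedge2\delta\to\dist(\cdot,D)\wedge2\delta$ uniformly everywhere, which proves the first claim.

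For the second, let $\psi(y):=\min\{1,(2-\dist(y,D)/\delta)_+\}$. This is local by the first claim. Take $\mathsf D$ to be the uniform limit of $\psi\,\mathsf C^n+(1-\psi)e$.
\end{proof}

\subsection{A Vector Field Without Zeros}
A \emph{state} is a pair $(y,\zeta)$, where $y=(y^1,y^2)$ is a pair of $\Sigma$-valued functions and $\zeta$ is a complex number with $|\zeta|\le2$. For pairs we use the maximum of the two norms, and we write $\mathbf e:=(e,e)$. The variable $\zeta$ is a clock. While it makes one turn, first $y^2$ and then $y^1$ will move from a codeword $u$ to $Su$.

Let $\lambda:\R\to[0,1]$ be $0$ on $(-\infty,1/8]$, $1$ on $[3/8,\infty)$, and affine in between. A \emph{track point} is a pair $(u,s)$ with $u\in D$ and $s\in[0,1)$, or with $u=e$ and $s\in(-1/8,0)$. Its position is
\[
Z(u,s):=\Big(u+\lambda(s-\tfrac12)(Su-u),\ u+\lambda(s)(Su-u)\Big).
\]
The first component is $u$ for $s\le5/8$, and the second is $Su$ for $s\ge3/8$. By Lemma~\ref{lem:line}, distinct track points with the same $s$ modulo $1$ have positions at distance at least $2/5$.

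A state is \emph{near} the track point $(u,s)$ if $\zeta=\varrho\exp(2\pi is)$ with $\varrho>0$ and
\[
r:=\max\{\|y-Z(u,s)\|,\,|\varrho-1|\}<\delta.
\]
A state is near at most one track point. If there is one, define
\begin{gather*}
\chi:=\min\{1,2-2r/\delta\}\cdot\min\{1,1+8s\},\qquad\alpha:=(1-2r/\delta)_+,\\
\mathsf V_1:=\big(Z(u,s)-y,\ (1-\varrho+i\alpha)\exp(2\pi is)\big).
\end{gather*}
Otherwise set $\chi:=0$. Finally, let
\[
\mathsf V_0:=\big(\mathbf e-y,\ 1-\zeta-5i\|y-\mathbf e\|\zeta\big),\qquad\mathsf V:=\chi\mathsf V_1+(1-\chi)\mathsf V_0.
\]

\begin{lemma}\label{lem:Vlocal}
The map $(y,\zeta)\mapsto\mathsf V(y,\E\zeta)$ is local, where $\zeta$ now ranges over functions with values in the disc of radius $2$.
\end{lemma}
\begin{proof}
The field $\mathsf V_0$ is local, so we consider $\chi(\mathsf V_1-\mathsf V_0)$. It vanishes unless $\E\zeta=\varrho\exp(2\pi i\phi)$ with $|\varrho-1|<\delta$. By a partition of unity in $\phi$, it suffices to treat the arcs $(-1/8,5/8)$ and $(3/8,1)$ separately.

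On the first arc, Lemma~\ref{lem:line} shows that the positions of the track points with $s\equiv\phi$, and their factors $\min\{1,1+8s\}$, are exactly
\[
\big(u,\ u+\lambda(\phi)(Su-u)\big),\qquad\min\big\{1,\max\{1+8\phi,\tfrac52\|u-e\|\}\big\},\qquad u\in D.
\]
Here, for $\phi<0$, we use that every codeword other than $e$ lies in $S(D)$. Substitute $u=\mathsf D(y^1)$ in these formulas, replace $r$ by $\max\{r,\dist(y^1,D)\wedge2\delta\}$, and replace $2-2r/\delta$ by its positive part. If the state is near a track point, this gives the correct values of $\chi$ and $\mathsf V_1$. Otherwise it gives $\chi=0$. The resulting expression is local by Lemma~\ref{lem:decode}.

On the second arc we argue in the same way with $u=\mathsf D(y^2)$ and the formulas
\[
\big(u+(1-\lambda(\phi-\tfrac12))(S^{-1}u-u),\ u\big),\qquad\min\big\{1,\max\{8\phi-7,\tfrac52\|u-e\|\}\big\}.
\]
By Lemma~\ref{lem:line}, the only case in which $u\in D$ does not correspond to a track point is $u=e$ with $\phi\le7/8$. In that case the factor is zero.
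\end{proof}

\begin{lemma}\label{lem:nozero}
The norm of $\mathsf V$ is bounded away from zero, uniformly over all admissible systems and all states.
\end{lemma}
\begin{proof}
Suppose that $\mathsf V\to0$ along a sequence of systems and states. Passing to a subsequence, we may assume that $\chi$ converges.

If $\chi\to0$, then $\mathsf V_0\to0$, so $\|y-\mathbf e\|\to0$ and $\zeta\to1$. The state is then eventually near a track point $(e,s)$ with $s\to0$ and $r\to0$. This gives $\chi\to1$, a contradiction.

If $\chi\to1$, then $\mathsf V_1\to0$. This forces both $r\to0$ and $\alpha\to0$, which is impossible.

So the limit of $\chi$ lies in $(0,1)$, and the states are eventually near track points $(u,s)$. We may assume that $s$, $r$, $\varrho$ and $\|y-\mathbf e\|$ converge. Multiply the second component of $\mathsf V$ by $\exp(-2\pi is)$. Its real and imaginary parts are
\begin{align}
&\chi(1-\varrho)+(1-\chi)(\cos2\pi s-\varrho),\label{eq:radial}\\
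&\chi\alpha-(1-\chi)\big(\sin2\pi s+5\varrho\|y-\mathbf e\|\big).\label{eq:angular}
\end{align}
Both tend to zero. Along a further subsequence, one of two cases holds.

\emph{Case 1: $u=e$ and $|s|\le1/8$.} Then $Z(u,s)=\mathbf e$, so the first component of $\mathsf V$ is $\mathbf e-y$, and $\|y-\mathbf e\|\to0$. We now use the same letters for the limits. If $s<0$, then \eqref{eq:angular} is positive, a contradiction. If $s\ge0$, then $\chi<1$ implies $r>\delta/2$ and $\alpha=0$. So \eqref{eq:angular} forces $s=0$, and then \eqref{eq:radial} forces $\varrho=1$. This gives $r=0$, again a contradiction.

\emph{Case 2: all other track points.} Here $s\ge0$, so $\chi<1$ implies $\alpha=0$. If $u=e$ and $1/8<s\le3/8$, then $\sin2\pi s>1/2$. Otherwise one component of $Z(u,s)$ is a codeword different from $e$, and
\[
\sin2\pi s+5\varrho\|y-\mathbf e\|\ge-1+5(1-\delta)(2/5-\delta)>1/2.
\]
In both situations \eqref{eq:angular} is at most $-(1-\chi)/2$, so it does not tend to zero.
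\end{proof}

\begin{proposition}\label{prop:rule}
There are a compact convex set $C\subset\R^N$, a finite set $\mathsf S\subset\Gamma$ and a Lipschitz function $\Phi:(\Fp\times C)^{\mathsf S}\to C$ such that the equation
\begin{equation}\label{eq:fixed}
b=\Phi\big((e\circ g,\,b\circ g)_{g\in\mathsf S}\big)\quad\text{almost surely}
\end{equation}
has no measurable solution $b:\Omega\to C$ on any admissible system.
\end{proposition}
\begin{proof}
Let $C:=\Sigma\times\Sigma\times\{|\zeta|\le2\}$, and define
\[
F(y,\zeta):=(y,\E\zeta)+\tfrac1{200}\mathsf V(y,\E\zeta).
\]
This map takes values in $C$. Indeed, its first component is a convex combination of $y$, $\mathbf e$ and a track position. The second component of $\mathsf V$ has modulus at most $13$. If $|\E\zeta|\ge3/2$, then $\mathsf V=\mathsf V_0$, and the real inner product of this component with $\E\zeta$ is at most $-3/4$. So the second component of $F$ stays in the disc.

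By Lemma~\ref{lem:nozero} and Jensen's inequality, there is $c_1>0$ with $\E|F(b)-b|\ge c_1$ for all admissible systems and all $b:\Omega\to C$. By Lemma~\ref{lem:Vlocal}, $F$ is uniformly within $c_1/4$ of a map of finite range. The continuous function defining that map is uniformly within $c_1/4$ of a Lipschitz function $\Phi$, which we may take to be $C$-valued by projecting onto $C$. Then the two sides of \eqref{eq:fixed} differ by at least $c_1/2$ in $L^1$.
\end{proof}

\section{Proofs of the Results in Section~\ref{subsec:nonexist}}\label{sec:proof-main}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $C$, $\mathsf S$ and $\Phi$ from Proposition~\ref{prop:rule}. After enlarging $\mathsf S$, we may assume that it is symmetric and contains the identity and all basic gates.

\emph{Step 1: the graph.} Let $H$ be the graph on $X$ that joins $x$ to $gx$ whenever $g\in\mathsf S$ and $gx\ne x$. A Borel graph of bounded degree has a Borel proper coloring with finitely many colors \cite{KST}. So there is a Borel map $\mathsf c:X\to\{1,\dots,L\}$ that gives different colors to distinct points at $H$-distance at most $2$. Put $e(x):=x_1(0)$, and define the type of $x$ by
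\[
\theta(x):=\big(\mathsf c(gx),\,e(gx)\big)_{g\in\mathsf S}.
\]
There are finitely many types. The type determines $\deg_H(x)$ and which $g\in\mathsf S$ fix $x$.

Let $M$ be a large integer. On $X\times\{1,\dots,M\}$, join $(x,j)$ to $(x,j')$ for all $j'\ne j$, and to $(x',j)$ for all $H$-neighbors $x'$ of $x$. The vertex $(x,j)$ has type $\theta(x)$ and degree $n_x:=M-1+\deg_H(x)$. This is a graphing. Let $(G,o,\theta)$ be the component of a random point. It is unimodular and has bounded degrees. We fix $M$ so that $n_x/(M-1)<\rho$ for all $x$ and $\rho|\mathsf S|<M-1$.

\emph{Step 2: the game.} Let $\A:=(\R^N)^L$, with one block for each color, and let $\Pi_C$ be the projection onto $C$. For $x\in X$, $z=(z^1,\dots,z^L)\in\A$ and $g\in\mathsf S$, set
\[
b_g(z):=\begin{cases}\Pi_C\big(\tfrac{n_x}{M-1}\,z^{\mathsf c(x)}\big),&gx=x,\\[2pt]\Pi_C\big(n_x\,z^{\mathsf c(gx)}\big),&gx\ne x.\end{cases}
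\]
For a parameter $t\in(0,1)$, let $\beta(z,\theta(x))\in\A$ be the vector whose block $\mathsf c(x)$ is
\begin{equation}\label{eq:response}
(1-t)\,b_{\mathrm{id}}(z)+t\,\Phi\big((e(gx),b_g(z))_{g\in\mathsf S}\big)\in C,
\end{equation}
and whose other blocks are zero. It depends on $x$ only through $\theta(x)$. Its Lipschitz constant in $z$ is at most $n_x/(M-1)+O(t)$, and we fix $t$ so that this is at most $\rho$.

Identify the types with distinct points of $\A$. Extend $\beta$ to all $\theta\in\A$ by means of Lipschitz bump functions with values in $[0,1]$ and disjoint supports around these points. The extension is bounded, $\rho$-Lipschitz in $z$ and Lipschitz in $\theta$. Let $\A_0$ be a closed ball containing its range, and set
\[
U(a,z,\theta):=-\tfrac12|a-\beta(z,\theta)|^2.
\]
Assumption~\ref{ass} holds with $\gamma_U=1$ and $\ell_U=\rho$, and the best response is $\beta$.

\emph{Step 3: equilibria are fixed points.} Let $a$ be an equilibrium on a realization of $G$, and let $\Delta$ be the supremum of $|a_{(x,j)}-a_{(x,j')}|$ over all $x,j,j'$. The local averages at $(x,j)$ and $(x,j')$ differ by at most $(1+\deg_H(x))\Delta/n_x$. Hence $\Delta\le\rho|\mathsf S|\Delta/(M-1)$, and so $\Delta=0$.

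Thus $a_{(x,j)}$ does not depend on $j$. It has a value $b(x)\in C$ in block $\mathsf c(x)$ and is zero elsewhere. Since $x$ and its $H$-neighbors have distinct colors, $b_g(z_{(x,j)}(a))=b(gx)$ for all $g\in\mathsf S$. By \eqref{eq:response},
\begin{equation}\label{eq:orbit}
b(x)=\Phi\big((e(gx),b(gx))_{g\in\mathsf S}\big)
\end{equation}
at every vertex.

\emph{Step 4: there is no unimodular equilibrium.} Suppose that $\Q$ is the law of one. For $g\in\mathsf S$, the bijection $(x,j)\mapsto(gx,j)$ of the vertex set can be read off from the marked graph. It fixes a vertex if $\mathsf c(gx)=\mathsf c(x)$, and otherwise sends it to its unique neighbor of color $\mathsf c(gx)$. By \eqref{eq:MTP}, moving the root along this bijection preserves $\Q$. These moves satisfy the relations of $\Gamma$ almost surely. They therefore define a measure-preserving action of $\Gamma$ on a subset of $\mathcal G_*[\A\times\A_0]$ of full measure.

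Regard the values of $e$ and $b$ at the root as functions on this space. On $X$, the function $e$ is $\Gamma_1$-invariant, linear and multiplicative, and it satisfies $e\circ\hat\kappa=e$ and $e\circ\hat\iota=-e$. These identities and \eqref{eq:piece} hold at every point of $X$, so they hold almost surely for the new action. Moreover, $e(\hat\sigma^kx)=x_1(k)$ is almost surely nonzero for some $k$. Hence almost every ergodic component of the new action is an admissible system. By \eqref{eq:orbit}, $b$ solves \eqref{eq:fixed} on almost every component. This contradicts Proposition~\ref{prop:rule}.

\emph{Step 5: the gap.} The degrees are bounded and the marks lie in a compact set. So the laws of unimodular action profiles form a compact set. The regret $\frac12|a_o-\beta(z_o(a),\theta_o)|^2$ is bounded and continuous. If there were laws $\Q_n$ with $\Q_n(\reg>1/n)\le1/n$, any limit point would be a unimodular equilibrium. By Step 4 this is impossible, which yields the required $\eps$.
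\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:finite}]
Let $\mathcal N$ be a finite $h$-net of $\A_0$, and suppose that there is a unimodular mixed equilibrium. Let $\bar a_v$ be the mean action of player $v$. Let $\bar\beta_v\in\A_0$ be the mean of $\beta(z_v,\theta_v)$ over the randomization of her neighbors. Up to an additive constant, her expected utility from an action $b$ is $-\frac12|b-\bar\beta_v|^2$. So her strategy is supported within distance $h$ of $\bar\beta_v$.

It follows that $|\bar a_v-\bar\beta_v|\le h$, and that every action is within $2h$ of its mean. Therefore $|\bar\beta_v-\beta(z_v(\bar a),\theta_v)|\le2\rho h$. The means $\bar a$ thus form a unimodular action profile with $\reg\le\frac12(1+2\rho)^2h^2$. For small $h$ this contradicts Theorem~\ref{thm:main}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:AL}]
If the graph were sofic, Proposition~\ref{prop:sofic} would give a unimodular equilibrium, contrary to Theorem~\ref{thm:main}.
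\end{proof}

\end{document}
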